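\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{\bf Example}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\bH}{{\mathbf H}}
\newcommand{\bL}{{\mathbf L}}
\newcommand{\bl}{{\boldsymbol\ell}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Harder--Narasimhan decompositions of toric surfaces]{Harder--Narasimhan decompositions and limits of K\"ahler metrics on toric surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

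\begin{abstract}
We describe how a toric surface breaks up when the Calabi functional is minimized in a K\"ahler class with no extremal metric. The momentum polygon is cut canonically, along finitely many disjoint chords, into stable polygons and ruled quadrilaterals. Sz\'ekelyhidi's optimal destabilizing function is affine on the former, and is given by an explicit integrable system on the latter. Every minimizing sequence of toric metrics subconverges to an extremal metric over the interior of each stable piece, and collapses over each ruled piece, with an explicit limit. This gives the decomposition predicted by Donaldson, with a necessary correction: on a collapsing piece, the limiting scalar curvature need not be affine.
\end{abstract}

\maketitle

\section{Introduction}
This article is about Calabi's problem \cite{calabi} in the K\"ahler classes where it has no solution. An extremal metric minimizes the $L^2$-norm of the scalar curvature in its class. When there is no such metric, one can still take a minimizing sequence and ask what becomes of the manifold.

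For a toric variety with momentum polytope $\Delta$, Donaldson \cite[Conj.~7.2.3]{Do} proposed an answer modelled on the Harder--Narasimhan filtration. The polytope should fall into finitely many semistable sub-polytopes, whose new facets carry zero measure. Over the stable ones, the metrics should converge to complete extremal metrics. Over the others a circle should collapse; in dimension two these pieces were expected to be parallelograms, or more generally trapezoids \cite[\S4]{Sz}. The complete metrics in this picture were studied by Apostolov, Auvray and Sektnan \cite{AAS}, whose work is our starting point. Our subject is the decomposition itself, and the convergence.

The main general result so far is due to Sz\'ekelyhidi \cite{Sz}. He attached to $\Delta$ a concave function $B$, the {\it optimal density}, and showed that it is the $L^2$-limit of the scalar curvature along the Calabi flow, if the flow exists for all time. {\it Assuming} that $B$ is piecewise affine, he showed that its domains of linearity are semistable. Li--Lian--Sheng \cite{LLS} proved that $B$ is bounded. Li--Sheng--Yao \cite{LSY} recently proved that it is Lipschitz, and recorded as open the question whether it is piecewise affine. Quadrilaterals were investigated by explicit methods in \cite{ACG,lars}. As for the metrics, limits of minimizing sequences were found in \cite{Sz2} on certain ruled surfaces, where the problem has one variable. We treat all toric surfaces, all K\"ahler classes and all toric minimizing sequences.

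\begin{defn}\label{d:ruling}
A {\it chord} of a convex polygon $\Delta$ is a closed segment with ends on $\partial\Delta$ which meets the interior $\Delta^0$. A {\it ruled quadrilateral} in $\Delta$ is the image of a real analytic embedding
$$[t_0,t_1]\times[-1,1]\ni(t,\xi)\longmapsto \tfrac{1+\xi}{2}\,v(t)+\tfrac{1-\xi}{2}\,v'(t),$$
where $v(t)$ and $v'(t)$ move along two edges of $\Delta$. The chords $t={\rm const}$ are its {\it rulings}.
\end{defn}

In Section~\ref{s:density} we recall the toric formalism, in which a metric is given by a symplectic potential $u$ with inverse Hessian $\bH^u$. In Section~\ref{s:chords} we construct the decomposition. As in \cite{Sz}, we express the optimality of $B$ by a mass transport which preserves barycentres. The central fact is that this transport can only split along disjoint chords. It extends the reduction to simple creases of Donaldson \cite{Do} and Wang--Zhou \cite{WZ}, and the difficulty is that $B$ may be neither positive nor affine. Finiteness then comes from an algebraic identity.

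In Section~\ref{s:limits} we turn to minimizing sequences. These satisfy no equation, and we have no pointwise control of their curvature. We show that if the potentials degenerated over a stable piece, the transport would split there. The outcome is the following.

\begin{thm}\label{main}
Let $(\Delta,\bL)$ be a labelled polygon with $d$ edges, for instance the momentum polygon of a compact toric K\"ahler surface, and let $B$ be its optimal density. There is a canonical family of at most $2(d-3)$ pairwise disjoint chords which cut $\Delta$ into pieces $Q$ of the two kinds below. Here $(u_j)$ denotes any minimizing sequence in the sense of Definition~\ref{d:minimizing}.
\begin{enumerate}
\item[\rm (a)] {\rm Stable pieces.} The polygon $Q$, with zero measure on the cuts, is stable, and $B|_Q$ is its extremal affine function. After passing to a subsequence and adding affine functions, $u_j$ converges in $C^2_{\rm loc}(Q^0)$ to the potential of a smooth extremal K\"ahler metric on $Q^0\times\T$, with scalar curvature $B$.
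\item[\rm (b)] {\rm Ruled pieces.} The polygon $Q$ is a ruled quadrilateral, $B$ is real analytic on $Q$, and $dB$ is constant along each ruling. The rulings and $B$ are given by Proposition~\ref{p:ode}. The area of the torus orbits tends to $0$ in $L^1(Q)$, and $\bH^{u_j}$ converges weakly on $Q^0$ to the degenerate tensor \eqref{H-limit}.
\end{enumerate}
\end{thm}

Call a ruled piece {\it curved} if $B$ is not affine on it. Such pieces are absent from the conjectural picture. In the last Section~\ref{s:examples} we show that they cannot be left out.

\begin{thm}\label{t:curved}
Every smooth compact toric surface has a toric blow-up on which a non-empty open set of K\"ahler classes have a curved ruled piece.
\end{thm}

If a polygon is divided into finitely many semistable polygons whose extremal affine functions fit together to a concave function, then this function is $B$ \cite[\S4]{Sz}. Thus a finite Harder--Narasimhan subdivision in that sense exists exactly when there is no curved piece, and Theorem~\ref{main} is the form of the decomposition which holds in general. We stress that the convergence in (a) is an interior statement. Apart from the averaged estimate \eqref{cusp} at the cuts, we do not study the limit metric near $\partial Q$, and we do not claim here that it is complete or unique.

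\section{The optimal density of a labelled polygon}\label{s:density}

\subsection{Labelled polygons and stability of pairs}
Our conventions are those of \cite{AAS}. A {\it labelled polygon} $(\Delta,\bL)$ is a compact convex polygon $\Delta=\{L_1\ge0,\dots,L_d\ge0\}\subset\R^2$, with one affine function $L_i$ chosen for each edge. Let $d\mu$ be the Lebesgue measure, and define a positive measure $d\sigma$ on the edges by $dL_i\wedge d\sigma=\pm2\,d\mu$. (This is twice the measure $d\nu$ of \cite{AAS}.) We write $G^0$ for the relative interior of a convex set $G$, and $f_\pm=\max(\pm f,0)$.

The space $\cS(\Delta,\bL)$ consists of the functions $u$ such that $u-\frac12\sum L_i\log L_i$ is smooth on $\Delta$, and whose restrictions to $\Delta^0$ and to the open edges have positive Hessian. The matrix $\bH^u=(H_{kl})=(\Hess u)^{-1}$ is then smooth on $\Delta$, and its determinant vanishes on $\partial\Delta$. With $\T$ the real $2$-torus, the K\"ahler metric
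$$g_u=\sum u_{,kl}\,dx_kdx_l+\sum H_{kl}\,d\theta_kd\theta_l$$
on $\Delta^0\times\T$ has scalar curvature $s(u)=-\sum H_{kl,kl}$. When $(\Delta,\bL)$ is Delzant, these are the toric metrics in the corresponding K\"ahler class \cite{Abreu,Guillemin}.

For a convex polygon $Q\subset\Delta$ and a function $A$, put
$$\cL_{Q,A}(f)=\int_{Q\cap\partial\Delta}f\,d\sigma-\int_QAf\,d\mu .$$
Donaldson's integration by parts formula \cite[Lem.~3.3.5]{Do} reads
\begin{equation}\label{byparts}
\cL_{\Delta,s(u)}(f)=\int_\Delta\tr(\bH^u\Hess f)\,d\mu ,
\end{equation}
for $f$ smooth on $\Delta$ and for $f=u$. By approximation, $\cL_{\Delta,s(u)}\ge0$ on continuous convex functions. Likewise, if $\ell$ is affine with $|d\ell|=1$ and vanishes on a chord $c$, then
\begin{equation}\label{crease}
\cL_{\Delta,s(u)}(\ell_+)=\int_c\bH^u(d\ell,d\ell).
\end{equation}

\begin{defn}
The {\it extremal affine function} of $Q$ is the unique affine function $s_Q$ such that $\cL_{Q,s_Q}$ vanishes on affine functions. We call $Q$ {\it semistable} if $\cL_{Q,s_Q}(f)\ge0$ for all continuous convex $f$ on $Q$, and {\it stable} if moreover equality holds only for affine $f$.
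\end{defn}

If $Q$ is stable, then so is the pair $(Q,F)$ in the sense of \cite{AAS}, where $F$ is the union of the edges of $Q$ which are not in $\partial\Delta$.

\begin{thm}[\cite{Sz}, \S3]
There is a unique upper semicontinuous concave function $B\colon\Delta\to[-\infty,\infty)$ in $L^2(d\mu)\cap L^1(d\sigma)$ such that
\begin{equation}\label{optimal}
\cL_{\Delta,B}(f)\ge0\ \text{ for all convex } f\in L^2(d\mu)\cap L^1(d\sigma),\qquad \cL_{\Delta,B}(B)=0 .
\end{equation}
\end{thm}

The proof does not use the Delzant condition; $-B$ is the minimizer of $\frac12\int f^2d\mu+\int f\,d\sigma$ among convex functions. We shall see in Proposition~\ref{p:paving} that $B$ is finite and continuous. From now on we write $\cL_Q=\cL_{Q,B}$ and $\cL=\cL_{\Delta,B}$.

\subsection{Minimizing sequences}
If $\cL_{\Delta,A}\ge0$ on continuous convex functions, then $\int(A-B)B\,d\mu=\cL_{\Delta,A}(-B)\ge0$, that is,
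\begin{equation}\label{pythagoras}
\|A\|_{L^2}^2\ge\|B\|_{L^2}^2+\|A-B\|_{L^2}^2 .
\end{equation}

\begin{defn}\label{d:minimizing}
A sequence $u_j\in\cS(\Delta,\bL)$ is {\it minimizing} if $\|s(u_j)\|_{L^2}\to\|B\|_{L^2}$. By \eqref{pythagoras}, this means that $s(u_j)\to B$ in $L^2(\Delta)$.
\end{defn}

For a Delzant polygon, these are exactly the sequences which minimize the Calabi functional among toric metrics. Indeed, by \cite{CLS} and \cite{LLS}, the latter resting on \cite{CC}, a smooth function $A$ is of the form $s(u)$ if and only if the following holds: $\cL_{\Delta,A}$ vanishes on affine functions, and there is $\lambda>0$ with $\cL_{\Delta,A}(f)\ge\lambda\int f\,d\sigma$ for all convex $f\ge0$ vanishing at a fixed interior point. For any $u_0\in\cS(\Delta,\bL)$, the function $(1-\epsilon)B+\epsilon s(u_0)$ satisfies this condition. So does any smooth function uniformly close to it and having the same moments of order $\le1$, since $\int f\,d\mu\le C\int f\,d\sigma$ for such $f$. Hence $\inf\|s(u)\|_{L^2}=\|B\|_{L^2}$. By \cite[\S5]{Sz}, any toric Calabi flow which exists for all time is minimizing.

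\section{Null chords and the decomposition of a polygon}\label{s:chords}

\subsection{Transports and pavings}
The convex open set $\Omega=\{x\in\Delta^0:B(x)>0\}$ is not empty, because $\int B\,d\mu=\sigma(\partial\Delta)$. By concavity, $\{B=0\}$ then has measure zero. Consider the positive measures
$$\mu_+=B_+d\mu,\qquad \mu_-=d\sigma+B_-d\mu .$$
By \eqref{optimal}, $\int f\,d\mu_+\le\int f\,d\mu_-$ for all continuous convex $f$. The Cartier--Fell--Meyer theorem \cite{CFM} states that, for any two such measures, there is a Borel family of probability measures $\pi_x$ on $\Delta$, with barycentre $x$, such that $\int\pi_x\,d\mu_+(x)=\mu_-$. We call such a family a {\it transport}. Thus
\begin{equation}\label{jensen}
\cL(f)=\int_\Omega\Big(\int f\,d\pi_x-f(x)\Big)d\mu_+(x).
\end{equation}
For almost every $x\in\Omega$, the measure $\pi_x$ gives no mass to $\Delta^0\cap\{B\ge0\}$; in particular $\pi_x\ne\delta_x$. The next notion is borrowed from martingale transport \cite{DT,GKL}.

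\begin{defn}\label{d:paving}
A {\it paving} for a transport $\pi$ is a measurable assignment of a compact convex set $G_x\subset\Delta$, called a {\it cell}, to almost every $x\in\Omega$, such that
\begin{itemize}
\item $x\in G_x^0$ and $\pi_x(G_x)=1$;
\item distinct cells have disjoint relative interiors;
\item $B$ is finite and affine on each cell.
\end{itemize}
\end{defn}

\begin{ex}\label{ex:contact}
If $B$ is differentiable at $x\in\Omega$, let $G_x$ be the set where $B$ agrees with its tangent affine function at $x$. As $\cL(B)=0$, formula \eqref{jensen} gives $\pi_x(G_x)=1$ for almost all $x$. If $G_x^0$ meets $G_{x'}$ then $G_x\subset G_{x'}$, so distinct cells have disjoint relative interiors. If $G_x$ is a segment, then $x\in G_x^0$ because $\pi_x\ne\delta_x$. The two-dimensional cells are countably many, so their boundaries are negligible. We obtain the {\it contact paving} of $B$.
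\end{ex}

\begin{defn}
A chord $\Delta\cap\{\ell=0\}$, with $\ell$ affine, is {\it null} if $\cL(\ell_+)=0$.
\end{defn}

Our main tool is the following result, which is proved in Appendix~\ref{AppendixA}.

\begin{prop}\label{p:paving}
The function $B$ is continuous on $\Delta$, and $|B|\le\max B$. Furthermore, any paving has the following properties, once a negligible set of points $x$ is discarded.
\begin{enumerate}
\item[\rm (a)] Almost every point of $\Delta$ lies in the relative interior of a cell.
\item[\rm (b)] A cell which is not two-dimensional lies on a null chord $c$, and contains $c\cap\Omega$.
\item[\rm (c)] A two-dimensional cell $G$ is the intersection of $\Delta$ with a family of half-planes, each bounded by a null chord which meets $G\cap\Omega$.
\end{enumerate}
Consequently, a convex polygon in $\Delta$ whose interior meets no null chord lies in a single cell, and $B$ is affine on it.
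\end{prop}

\subsection{Null chords}

\begin{lemma}\label{l:null}
\begin{enumerate}
\item[\rm (a)] If a polygon $Q$ is cut out of $\Delta$ by finitely many null chords, then $\pi_x(Q)=1$ for almost all $x\in Q\cap\Omega$, and $\cL_Q\ge0$ on continuous convex functions. In particular $\cL_Q$ vanishes on affine functions.
\item[\rm (b)] On a null chord, $B$ is affine, and positive at the midpoint.
\item[\rm (c)] Distinct null chords are disjoint.
\item[\rm (d)] The null chords form a compact set of chords.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\cL(\ell_+)=0$, then by \eqref{jensen} almost every $\pi_x$ is carried by the closed side of $\{\ell=0\}$ containing $x$. Chords are negligible for $\mu_\pm$, so $\pi$ sends $\mu_+|_Q$ to $\mu_-|_Q$. Hence \eqref{jensen} holds for $\cL_Q$, with $\Omega\cap Q$ in place of $\Omega$, and (a) follows.

Let $v$ be an end of a null chord $c$, and $Q$ one of its two sides. Write the points of $Q$ as $v+r(e-v)$, with $0\le r\le1$ and $e$ on an edge of $Q$ not containing $v$. Then $r$ is a convex function on $Q$, so (a) gives
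$$\int_QB(1-r)\,d\mu\ge\int_{Q\cap\partial\Delta}(1-r)\,d\sigma>0 .$$
Thus $\int_0^1B(v+r(e-v))\,r(1-r)\,dr>0$ for some $e$, and $B(\frac{v+e}2)>0$ by Jensen's inequality. The convex set $\{e\in\Delta:B(\frac{v+e}{2})>0\}$ therefore meets both sides of $c$, so it meets $c$. It follows that $B$ is positive somewhere on each half of $c$, hence at the midpoint.

Suppose that two null chords cross at $w\in\Delta^0$. Each of the four sectors $Q$ has $\int_QB\,d\mu=\sigma(Q)>0$, so its interior meets $\Omega$. By convexity $w\in\Omega$. If $\ell_+$ is supported in a small neighbourhood of $w$ in a sector $Q$, and $\ell(w)>0$, then $\cL_Q(\ell_+)<0$. This contradicts (a). So null chords do not meet in $\Delta^0$.

Now take the contact paving. By the last step and Proposition~\ref{p:paving}(c), a null chord which meets a two-dimensional cell within $\Delta^0$ is contained in it, and $B$ is then affine on the chord. Let $c$ be any other null chord, and $w\in c^0$. Choose points $w_i\to w$ in the relative interiors of cells $G_i$. If $G_i$ is a segment, let $c_i$ be its chord. Otherwise let $c_i$ be a chord bounding $G_i$ which separates $w_i$ from $w$, and replace $w_i$ by $c_i\cap[w_i,w]$. In both cases $B$ is affine on the convex hull of $w_i$ and $c_i\cap\Omega$. As $c_i$ does not cross $c$, we have $c_i\to c$. So $B$ is affine on the convex hull of $w$ and the non-empty interval $c\cap\Omega$. This proves (b).

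Suppose that $[v,e_1]$ and $[v,e_2]$ are distinct null chords. Let $Q$ be the sector between them, $T$ the triangle $ve_1e_2$, and $\ell$ the affine function with $\ell(v)=1$ and $\ell(e_i)=0$. By concavity and (b),
$$-\cL_Q(\ell_+)=\int_TB\ell\,d\mu\ge\tfrac1{12}\Vol(T)\big(2B(v)+B(e_1)+B(e_2)\big)>0 .$$
This contradicts (a), and proves (c).

Finally, a side $Q$ of a null chord is the convex hull of the arc $Q\cap\partial\Delta$. Hence $\sigma(Q)=\int_QB\,d\mu\le C\Vol(Q)\le C'\sigma(Q)^2$, and $\Vol(Q)$ is bounded away from $0$. Being null is a closed condition, so (d) follows.
\end{proof}

\subsection{The null chords between two edges}\label{s:two-edges}
For closed edges $E\ne E'$, let $\cN(E,E')$ be the set of null chords joining them. If $E$ and $E'$ are not parallel, we take half their labels as coordinates, and multiply $d\mu$ and $d\sigma$ by a common constant, which does not change $B$. Then
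\begin{equation}\label{coordinates}
E\subset\{y=0\},\quad E'\subset\{x=0\},\quad d\mu=dx\,dy,\quad d\sigma|_E=dx,\quad d\sigma|_{E'}=dy .
\end{equation}
We denote by $(a,b)$ the chord from $(a,0)$ to $(0,b)$. The next two propositions are proved in Appendix~\ref{AppendixB}.

\begin{prop}\label{p:finite}
The set $\cN(E,E')$ either has at most two elements or is an arc. It is empty if $E$ and $E'$ are adjacent.
\end{prop}

\begin{prop}\label{p:ode}
If $\cN(E,E')$ is an arc, its members are the rulings of a ruled quadrilateral $Q$. There are real analytic functions $k>0$, $z$ and $m\in(-1,1)$ of $t$ such that $B=k(1+z\xi)$ on $Q$, and $d\mu$ is $(1+m\xi)\,d\xi\,dt$ times a function of $t$.

If $E$ and $E'$ are parallel, then $k,z,m$ are constant and $B$ is affine on $Q$. Otherwise, with $t=\frac12\log(ab)$, the rulings are given by
\begin{equation}\label{ab}
\frac6b=k\Big(1+z+\frac2{1+m}\Big),\qquad\frac6a=k\Big(1-z+\frac2{1-m}\Big),
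\end{equation}
where
\begin{equation}\label{ode}
\frac{1+m^2}{1-m^2}\,\frac{d}{dt}\begin{pmatrix}z\\ m\\ \log k\end{pmatrix}
=\begin{pmatrix}2z-m(1-z^2)\\ z(1-m^2)-2m\\ -1-mz\end{pmatrix}.
\end{equation}
The function $I=(1-m^2)(1-z^2)+4mz$ is a first integral. We have $I\le0$, with equality if and only if $B$ is affine on $Q$. In all cases $dB$ is constant along the rulings.
\end{prop}

\subsection{The decomposition}
Define the {\it cuts} to be the null chords which are not interior members of an arc $\cN(E,E')$. They are disjoint by Lemma~\ref{l:null}. To count them, partition $\partial\Delta$ into half-open edges, so that each null chord determines a pair of edges. These pairs are non-adjacent, and no two of them interlace. There are therefore at most $d-3$ of them, as for non-crossing diagonals of a $d$-gon. Each pair contributes at most two cuts.

An interior member of an arc has its ends in the open edges, so it belongs to no other set $\cN(E,E')$. Thus each arc fills exactly one piece of the subdivision by the cuts. We call these pieces {\it ruled}. If $Q$ is any other piece, its interior meets no null chord. Then $B$ is affine on $Q$, and Lemma~\ref{l:null}(a) shows that $B=s_Q$ and that $Q$ is semistable.

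\begin{lemma}\label{l:irreducible}
Let $Q$ be a piece which is not ruled, and $\pi$ a transport. Suppose that sets $G_x\subset Q$, given for almost all $x\in Q\cap\Omega$, satisfy the conditions of Definition~\ref{d:paving}. Then $G_x=Q$ for almost all $x$. In particular, $Q$ is stable.
\end{lemma}

\begin{proof}
For $x\in\Omega\setminus Q$, intersect the contact cell of $x$ with the closure of the component of $\Delta\setminus Q$ containing $x$. By Lemma~\ref{l:null}(a), this completes the $G_x$ to a paving. By Proposition~\ref{p:paving}, $Q$ lies in one cell, which is the first assertion.

If $f$ is continuous and convex on $Q$ with $\cL_Q(f)=0$, its contact sets satisfy the hypothesis, as in Example~\ref{ex:contact}. So $f$ is affine.
\end{proof}

This proves the assertions of Theorem~\ref{main} which do not involve $(u_j)$.

\section{Limits of minimizing sequences}\label{s:limits}
Let $(u_j)$ be minimizing, and write $s_j=s(u_j)$ and $\bH_j=\bH^{u_j}$.

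\subsection{The potentials on a stable piece}

\begin{prop}\label{p:C0}
Let $Q$ be a stable piece. Along a subsequence, there are affine functions $\ell_j$ such that $u_j-\ell_j$ is locally uniformly bounded on $Q^0$.
\end{prop}

\begin{proof}
{\bf Step 1. A limiting transport.}
Let $\cP$ be the compact metrizable space of probability measures on $\Delta$, and write $\bar\rho$ for the barycentre of $\rho\in\cP$. As $\cL_{\Delta,s_j}\ge0$, there is a transport $\pi^j$ from $(s_j)_+d\mu$ to $d\sigma+(s_j)_-d\mu$. Let $\Theta_j$ be the image of $(s_j)_+d\mu$ under the map $x\mapsto\pi^j_x\in\cP$. Put $J_j(\rho)=\int u_j\,d\rho-u_j(\bar\rho)\ge0$. By \eqref{byparts} with $f=u_j$,
$$\int_\cP J_j\,d\Theta_j=\cL_{\Delta,s_j}(u_j)=2\Vol(\Delta).$$
Pass to a subsequence such that $\Theta_j\to\Theta$ weakly and, for each integer $N$, the compact sets $\{J_j\le N\}$ have a Hausdorff limit $\cP_N$. Then $\Theta(\cP\setminus\cP_N)\le2\Vol(\Delta)/N$.

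The map $\rho\mapsto\bar\rho$ sends $\Theta$ to $\mu_+$, and $\int\rho\,d\Theta=\mu_-$. Disintegrating $\Theta=\int\Theta_x\,d\mu_+(x)$ along this map, we get a transport $\pi_x=\int\rho\,d\Theta_x(\rho)$ for $B$. Call $\rho$ {\it good} if it lies in some $\cP_N$, with $\bar\rho\in\Omega$ and $\rho(\Omega)=0$. Then $\Theta$-almost every $\rho$ is good. Let $O(\rho)$ be the relative interior of the convex hull of the support of $\rho$. It contains $\bar\rho$, and has positive dimension if $\rho$ is good.

\smallskip\noindent
{\bf Step 2. Domains of boundedness.}
For a sequence $\bl=(\ell_j)$ of affine functions with $\ell_j\le u_j$, let $D(\bl)$ be the set of limits of convergent sequences $p_j\in\Delta$ along which $(u_j-\ell_j)(p_j)$ is bounded. This set is convex. We need two facts.

(i) {\it If $\rho$ is good, then $O(\rho)\subset D(\bl)$ for some $\bl$.} Take $\rho_j\to\rho$ with $J_j(\rho_j)\le N$, and let $\ell_j$ be tangent to $u_j$ at $\bar\rho_j$ for large $j$. The convex set $\{u_j-\ell_j\le R\}$ has $\rho_j$-mass at least $1-N/R$. So every subsequential Hausdorff limit of these sets has $\rho$-mass at least $1-N/R$. If $p\in O(\rho)$, the $\rho$-masses of the half-planes containing $p$ have a positive lower bound. Hence, for $R$ large, $p$ lies in all these limits, and $p\in D(\bl)$.

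(ii) {\it Let $O\subset D(\bl)$ and $O'\subset D(\bl')$ be relatively open convex sets which meet and are not contained in a common line. Then $D(\bl)=D(\bl')$.} It is enough to see that $\ell_j-\ell'_j$ is bounded. We have $-(u_j-\ell_j)\le\ell_j-\ell_j'\le u_j-\ell'_j$. If $\ell_j-\ell_j'$ were unbounded, a normalized subsequence would converge to a non-zero affine function which is $\ge0$ on $O$ and $\le0$ on $O'$. It would vanish at a common point, hence on $O\cup O'$, which is impossible.

\smallskip\noindent
{\bf Step 3. The cells.}
By (ii), the two-dimensional sets $D(\bl)$ have disjoint interiors, so they are countably many. Take their closures as cells, and let $W$ be their union. For almost every $x\in W\cap\Omega$, the measure $\pi_x$ is carried by the cell of $x$, by (i) and (ii).

If $\rho$ is good and $\bar\rho\notin W$, then $O(\rho)$ is an open segment by (i). It contains the whole intersection of its line with $\Omega$, because $\rho(\Omega)=0$. By (ii), it misses the interiors of the cells above, and it meets another segment of this kind only if they are collinear. On each line, take as a cell the closure of the union of all these segments. For almost every $x\in\Omega\setminus W$, exactly one such cell contains $x$ in its relative interior, and it carries $\pi_x$. It depends measurably on $x$ by the measurable projection theorem.

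Intersect the cells with $Q$, for $x\in Q^0\cap\Omega$. By Lemma~\ref{l:null}(a) we may apply Lemma~\ref{l:irreducible}, and we find that $Q^0\subset D(\bl)$ for some $\bl$. A compact subset of $Q^0$ lies in the interior of the convex hull of finitely many points of $D(\bl)$. By convexity, $0\le u_j-\ell_j\le C$ on it.
\end{proof}

\subsection{Convergence on a stable piece}
We now adapt the interior estimates for Abreu's equation \cite{Do5,TW,Zhou} to scalar curvatures which converge only in $L^2$. We use Aleksandrov's maximum principle: if $\sum a_{kl}Z_{,kl}\ge-f$ on a bounded open set $O\subset\R^2$, with $(a_{kl})>0$, then
\begin{equation}\label{ABP}
\sup_OZ\le\sup_{\partial O}Z+C\,{\rm diam}(O)\,\big\|f/\sqrt{\det a}\,\big\|_{L^2(O)}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main}{\rm (a)}]
By Proposition~\ref{p:C0}, we may assume that $u_j\to u_\infty$ locally uniformly on $Q^0$. Write $u=u_j$, $\phi=\log\det\Hess u$, $w=e^{-\phi}$ and $y=du$. Let $\Box f=\sum(H_{kl}f_{,k})_{,l}$ be the Laplacian of $g_u$, and let $\langle\cdot,\cdot\rangle$ and $|\cdot|_g$ refer to $g_u$. The cofactor matrix $e^\phi\bH^u$ is divergence free. Hence
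$$\sum e^\phi H_{kl}w_{,kl}=-s_j,\quad\Box\phi=s_j,\quad\Box u=2-\langle d\phi,du\rangle,\quad\Box=\sum u_{,kl}\,\partial_{y_k}\partial_{y_l}.$$
Apply \eqref{ABP} on $\Delta^0$ to the first equation. As $w=0$ on $\partial\Delta$, we get $\sup w\le C\|s_j\sqrt w\|_{L^2}$, so $w\le C$ uniformly in $j$. Thus $\det\Hess u_\infty\ge1/C$ in the sense of Aleksandrov. In dimension two this implies that $u_\infty$ is strictly convex \cite[Ch.~2]{Figalli}.

Fix $p\in Q^0$. After adding one affine function to all the potentials, we have $u_\infty(p)<0$, and the sets $\Sigma_j=\{u_j<0\}$ lie in a fixed compact subset of $Q^0$ for $j$ large. On $\Sigma_j$, the functions $\eta=-u$ and $y$ are uniformly bounded. Put $\zeta=\phi+2\log\eta+|y|^2$, where $|y|$ is the Euclidean norm. We have $\Box|y|^2=2\tr\Hess u\ge4e^{\phi/2}$ and $\langle d|y|^2,du\rangle=2|y|^2$. Substituting $d\phi=d\zeta+2\,du/\eta-d|y|^2$ gives
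$$\Box\log\eta=-\frac{2+2|y|^2}{\eta}+\frac{|du|_g^2}{\eta^2}+\frac{\langle d\zeta,du\rangle}{\eta}\ge-\frac{2+2|y|^2}{\eta}-\frac14|d\zeta|_g^2 .$$
Therefore $Z=e^{\zeta/2}$, which vanishes on $\partial\Sigma_j$, satisfies
$$\Box Z\ge\frac Z2\Big(s_j+\frac4\eta\big(Ze^{-|y|^2/2}-1-|y|^2\big)\Big).$$
As $B$ is bounded, there is a constant $C_1$ such that $\Box Z\ge-\frac12Z|s_j-B|$ where $Z>C_1$. Apply \eqref{ABP} in the coordinates $y$. Since $dy=\det(\Hess u)\,d\mu$, we obtain
$$\sup Z\le C_1+C\,\|s_j-B\|_{L^2(d\mu)}\,\sup Z .$$
For $j$ large this bounds $Z$, and hence bounds $\phi$ from above near $p$.

So $\det\Hess u_j$ is locally pinched between positive constants, and the $u_j$ have a uniform modulus of convexity. Under these conditions, a bounded solution of the linearized Monge--Amp\`ere equation with right hand side in $L^2$ satisfies an interior H\"older estimate \cite{CG,LN}. This applies to $w$. Caffarelli's theorem \cite{Caffarelli} on potentials with H\"older determinant then gives local $C^{2,\alpha}$ bounds for $u_j$, and linear theory gives local $W^{2,2}$ bounds for $w$. Thus $u_j\to u_\infty$ in $C^2_{\rm loc}$, and $u_\infty$ is a strong solution of $\sum e^\phi H_{kl}w_{,kl}=-s_Q$. By Schauder theory it is smooth, and $s(u_\infty)=s_Q$.
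\end{proof}

Suppose that $\ell$ vanishes on a cut bounding $Q$, with $\ell\ge0$ on $Q$. The function $r\mapsto\cL((\ell-r)_+)$ is non-negative, vanishes at $0$, and is $C^{1,1}$ near $0$. By \eqref{crease} and Fatou's lemma,
\begin{equation}\label{cusp}
\int_{Q^0\cap\{\ell=r\}}\bH^{u_\infty}(d\ell,d\ell)=O(r^2).
\end{equation}
This is an averaged form of the second order vanishing required of the Donaldson metrics in \cite{AAS}.

\subsection{Collapse on a ruled piece}

\begin{proof}[Proof of Theorem~\ref{main}{\rm (b)}]
By \eqref{byparts} with $f$ quadratic, $\bH_j$ is bounded in $L^1(\Delta)$. The rulings of $Q$ are null, so \eqref{crease}, integrated over $t$, gives
$$\int_Q\bH_j(dt,dt)\,d\mu\le C\|s_j-B\|_{L^2}.$$
The torus orbits have area $4\pi^2\sqrt{\det\bH_j}$, and $\det\bH_j\le C\,\bH_j(dt,dt)\tr\bH_j$. So this area tends to $0$ in $L^1(Q)$.

It also follows that, on $\{t_0<t<t_1\}$, any weak limit of the measures $\bH_jd\mu$ has the form $\partial_\xi\otimes\partial_\xi\,d\lambda$, for a positive measure $\lambda$. For smooth $f$ supported in this set, \eqref{byparts} gives $\int f_{\xi\xi}\,d\lambda=\cL(f)$. On the other hand, let $h$ solve $h_{\xi\xi}=-(1+m\xi)B$, with $h=0$ at $\xi=\pm1$. Then
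$$\cL(f)=\int_Q\frac{h\,f_{\xi\xi}}{1+m\xi}\,d\mu .$$
Indeed, both sides vanish if $f$ is affine in $\xi$, by \eqref{balance} below, and they agree by integration by parts if $f=0$ at $\xi=\pm1$. As $f_{\xi\xi}$ is arbitrary, this determines $\lambda$. Computing $h$, we find that the whole sequence $\bH_j$ converges weakly to
\begin{equation}\label{H-limit}
\frac{k(1-\xi^2)\big(6+2(m+z)\xi+mz(1+\xi^2)\big)}{12(1+m\xi)}\;\partial_\xi\otimes\partial_\xi .
\end{equation}
This completes the proof of Theorem~\ref{main}.
\end{proof}

\section{Curved ruled pieces on smooth toric surfaces}\label{s:examples}

\subsection{An explicit quadrilateral}
Solve \eqref{ode} near $t_*=\frac12\log3$, with
$$(z,m,k)(t_*)=\big(\tfrac12,-\tfrac12,\tfrac{12}{11}\big),\qquad\text{so that } I=-\tfrac7{16}.$$
Define $a$ and $b$ by \eqref{ab}; at $t_*$ we get $(a,b)=(3,1)$. Define $\alpha$ by \eqref{alpha}. As shown in Appendix~\ref{AppendixB}, the equations \eqref{ode} and \eqref{alpha} are together equivalent to the linear system \eqref{linear}. In particular $\dot a=(1+m)a$ and $\dot b=(1-m)b$.

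For $t$ in a small closed interval around $t_*$, the segments $(a(t),b(t))$ therefore rule a quadrilateral $Q$. Give it the boundary measure $\sigma$ which is \eqref{coordinates} on the axes and zero on the other two edges, and put $B=k(1+z\xi)>0$. Let $A_t$ be the affine function which equals $B$ on the ruling $t$ and $\alpha(t)$ at the origin. By \eqref{envelope}, $\dot A_t=\dot\alpha\,(1-x/a-y/b)$ with $\dot\alpha>0$. Hence $B=\min_tA_t$, so $B$ is concave, analytic and not affine.

The relations \eqref{ab} are equivalent to \eqref{balance}. Since $B>0$, the left hand side of \eqref{balance} is at least the right hand side for every convex $g$. Integrating over $t$, we see that $(Q,\sigma,B)$ satisfies \eqref{optimal}.

\subsection{Perturbation to Delzant polygons}

\begin{lemma}\label{l:open}
Let $Q$ be a convex polygon, $\sigma$ a finite measure on $\partial Q$, and $B$ a continuous concave function satisfying \eqref{optimal} for $(Q,\sigma)$. Suppose that $B$ is analytic and not affine on some disc. Let $(\Delta_i,\bL_i)$ be labelled polygons with a bounded number of edges, such that $\Delta_i\to Q$ in the Hausdorff sense and $\sigma_i\to\sigma$ weakly. Then $\Delta_i$ has a curved ruled piece for $i$ large.
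\end{lemma}

\begin{proof}
Let $B_i$ be the optimal density of $\Delta_i$, and $M_i=\max B_i$. Since $B_i\ge-M_i$, concavity gives $B_i\ge M_i/2$ on a copy of $\Delta_i$ scaled by $1/4$. Hence
$$\tfrac1{64}M_i^2\Vol(\Delta_i)\le\int B_i^2\,d\mu=\int B_i\,d\sigma_i\le M_i\,\sigma_i(\partial\Delta_i),$$
and the $B_i$ are uniformly bounded. Let $B'$ be a subsequential limit. It is concave and bounded, so it extends continuously to $Q$ \cite{GKR}. Passing to the limit, $\cL_{Q,B'}\ge0$ on convex functions, where the boundary term is taken with respect to $\sigma$.

For $o\in Q^0$ and $0<r<1$, we have $(1-r)B_i(p)\le B_i((1-r)p+ro)+rM_i$. Letting $i\to\infty$ and then $r\to0$, we get $\limsup\int B_i\,d\sigma_i\le\int B'd\sigma$. So $\cL_{Q,B'}(B')\ge0$, and $B'$ satisfies \eqref{optimal}. Applying \eqref{pythagoras} in both directions gives $B'=B$. Thus $B_i\to B$ locally uniformly on $Q^0$.

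If infinitely many $\Delta_i$ had no curved piece, then by Theorem~\ref{main} these $B_i$ would be affine on each of a bounded number of convex pieces. Their limit $B$ would be affine on an open part of the disc, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:curved}]
Take the quadrilateral above, and give small positive measure to its two remaining edges. By Lemma~\ref{l:open}, we get a labelled quadrilateral $(Q,\bL)$ with a curved piece, and all nearby labelled quadrilaterals have one too. Primitive vectors have asymptotic density $6/\pi^2$ in the dilates of any disc. So for $N$ large there are primitive $e_1,\dots,e_4\in\Z^2$ with $e_i/N$ as close to $dL_i$ as we wish. Multiplying all labels by $N$ only divides $B$ by $N$. We thus obtain a labelled quadrilateral $\Delta'$, with normals $e_1,\dots,e_4$, which has a curved piece.

Any smooth compact toric surface has an iterated toric blow-up $X$ whose fan contains the rays of $e_1,\dots,e_4$. Then $\Delta'$ is the polygon of a nef class on $X$. As K\"ahler classes tend to this class, their Delzant polygons tend to $\Delta'$. So do their boundary measures, because the additional edges have fixed normals and their lengths tend to $0$. By Lemma~\ref{l:open}, all K\"ahler classes close to this nef class have a curved piece.
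\end{proof}

\appendix
\section{Proof of Proposition~\ref{p:paving}}\label{AppendixA}
Fix a paving. By Lusin's theorem, we may assume that its cells form a $\sigma$-compact family for the Hausdorff distance. We may also assume that no $\pi_x$ charges $\Delta^0\cap\{B\ge0\}$. Every cell then has dimension $1$ or $2$, and only countably many have dimension $2$. Let $m_G$ and $M_G>0$ be the minimum and maximum of $B$ on a cell $G$.

\subsection{Localization}
Split the one-dimensional cells into countably many Borel families as follows: in each family, and in suitable affine coordinates, the open cells are graphs $x_2=r+\kappa(r)x_1$ over intervals containing a fixed $[-\delta,\delta]$. They are disjoint, so $\kappa$ is $1/\delta$-Lipschitz, and we extend it to $\R$ as such. The map $(x_1,r)\mapsto(x_1,r+\kappa(r)x_1)$ is locally Lipschitz, with Jacobian $1+\kappa'(r)x_1$. This is non-negative along the cell for almost every $r$, since all but countably many cells are limits of others in the family, which do not cross them.

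By the area formula, the ends of the one-dimensional cells form a negligible set. Moreover, on the union of these cells, $d\mu$ is a superposition of measures on the cells with {\it non-negative affine densities}.

The relative boundaries of all cells thus form a negligible set. As $\mu_-$ is absolutely continuous on $\Delta^0$, the restriction of $\pi_x$ to $\Delta^0$ is carried by $G_x^0$ for almost all $x$. Hence almost every point of $\{B<0\}$ lies in some $G^0_x$, which proves (a).

Let $Y$ be the union of the relative interiors of a Borel family of cells. On each of them take a convex function $g_G$, with $g_G\le0$ on $G\cap\partial\Delta$, and suppose that the resulting function $g$ on $Y$ is measurable with $Bg$ integrable. Jensen's inequality and the previous paragraph give
$$\int_Yg\,d\mu_+\le\int_Y\Big(\int g_{G_x}\,d\pi_x\Big)d\mu_+(x)\le\int_YgB_-\,d\mu ,$$
that is,
\begin{equation}\label{localization}
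\int_YBg\,d\mu\le0 .
\end{equation}

\begin{lemma}\label{l:max-min}
After discarding a negligible family of cells, $m_G+M_G\ge0$ for all $G$.
\end{lemma}

\begin{proof}
Let $G$ be a cell with $m+M<0$, where $m=m_G$ and $M=M_G$. Give it the measure $d\mu$ if it has dimension $2$, and the measure above otherwise. In both cases, the image of this measure under $B$ has a concave density $\omega$ on $[m,M]$. So $\omega(r)/(r-m)$ is non-increasing, and
$$\int_m^Mr(M-r)\,\omega(r)\,dr\le\frac{\omega(0)}{|m|}\int_m^Mr(M-r)(r-m)\,dr=\frac{\omega(0)(M-m)^3(M+m)}{12\,|m|}<0 .$$
If these cells had a union of positive measure, this would contradict \eqref{localization} with $g_G=B-M_G$.
\end{proof}

Applied to the contact paving, the lemma gives $B\ge-\max B$ almost everywhere, hence everywhere by upper semicontinuity. A finite upper semicontinuous concave function on a polygon is continuous \cite{GKR}. This is the first assertion of the proposition.

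\begin{lemma}\label{l:extreme}
If $v\in\Delta^0$ is an extreme point of a cell $G$, then $G$ contains points arbitrarily close to $v$ at which $B<0$.
\end{lemma}

\begin{proof}
If $G=G_x$ is a segment, $\pi_x$ charges $(x,v]\subset\Delta^0$. So $B$ is negative somewhere on $(x,v]$, and hence at $v$. Suppose that $G$ has dimension $2$ and that the claim fails. As $v$ is extreme, some cap $G\cap\{\ell>0\}$ containing $v$ lies in $\Delta^0\cap\{B\ge0\}$. For almost every $x$ in the cap, $\pi_x$ is then carried by $\{\ell\le0\}$, and cannot have barycentre $x$.
\end{proof}

\subsection{Links}
By Lemma~\ref{l:extreme}, $M_G$ is attained at a point of $G\cap\partial\Delta$. Consider cells $G_i$, points $w_i\in G_i$ converging to $w\in\Delta^0$, and points $p_i\in G_i\cap\partial\Delta$ with $B(p_i)=M_{G_i}$, converging to $p$. We call $[w,p]$, together with the sequence $G_i$, a {\it link}. The function $B$ is affine on a link, and Lemma~\ref{l:max-min} gives
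\begin{equation}\label{link}
B(p)\ge|B(w)| .
\end{equation}
We shall use the following remark.
\begin{itemize}
\item[$(*)$] If $(w,p)$ meets $G^0$, for a cell $G$ not contained in the line of the link, then $G_i=G$ for large $i$. Hence $G$ contains the link, has dimension $2$, and $M_G=B(p)$.
\end{itemize}
Indeed, every segment close to $[w,p]$ meets $G^0$, and $G_i^0$ contains such a segment.

\begin{lemma}\label{l:triangle}
Let $[w,p_1]$ and $[w,p_2]$ be links which span a non-degenerate triangle $T$, with $B(w)<0$. Let $G_{(i)}$ be the two-dimensional cell whose interior meets $(w,p_i)$, or the empty set if there is none. Then $T\subset G_{(1)}\cup G_{(2)}$.
\end{lemma}

\begin{proof}
Suppose that $R=T^0\setminus(G_{(1)}\cup G_{(2)})$ is not empty. By $(*)$, each non-empty $G_{(i)}$ contains $[w,p_i]$, so the two are not the same cell. Let $\lambda$ be the affine function with $\lambda(w)=0$ and $\lambda(p_i)=1$, and put $\gamma=-B(w)>0$.

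Consider the cells $G$ such that $G^0$ meets $R$. By $(*)$, $G^0$ misses both $(w,p_i)$. At most one of these cells has $w\in G^0$; it is a segment, and we ignore it. For the others, $G^0\cap\{\lambda<1\}$ does not meet $\partial T$, so it lies in $T^0$. These sets make up $R$, up to a negligible set. As $T\cap\{\lambda<1\}\subset\Delta^0$, we may take $g_G=(1-\lambda)_+$ in \eqref{localization}, and get
\begin{equation}\label{upper}
\int_RB(1-\lambda)\,d\mu\le0 .
\end{equation}

On the other hand, $B\ge\gamma(2\lambda-1)$ on $T$, by \eqref{link} and concavity. The length $\omega(r)$ of $R\cap\{\lambda=r\}$ is a linear function minus two non-negative concave functions, namely the widths of the sets $G_{(i)}\cap T$. So $\omega(r)/r$ is non-decreasing, and
$$\int_0^1(2r-1)(1-r)\,\omega(r)\,dr\ge2\omega(\tfrac12)\int_0^1(2r-1)(1-r)\,r\,dr=0 .$$
Hence equality holds in \eqref{upper}, and $B=\gamma(2\lambda-1)$ on the open set $R$. By concavity, $B\le\gamma(2\lambda-1)$ on $\Delta$.

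Equality in \eqref{upper} forces equality in Jensen's inequality. So for almost every $x\in R\cap\{\lambda>\frac12\}$, which is a set of positive measure, $\pi_x$ is carried by $G_x\cap\{\lambda\le1\}\subset T$. It must then charge $T\cap\{\lambda>\frac12\}$, where $B>0$. Therefore $\sigma(T)>0$, which means that $[p_1,p_2]\subset\partial\Delta$. Thus $\lambda\le1$ and $B\le\gamma$ on $\Delta$, whence $B\ge-\gamma$ on $\Delta$. But $w\in\Delta^0$, so $\Delta$ has points with $\lambda<0$, and there $B<-\gamma$.
\end{proof}

\subsection{End of the proof}
Let $G$ be a cell, and let $c=\Delta\cap\{\ell=0\}$ be a chord of the following kind: it contains $G$ if $G$ is a segment, and it supports $G$ at a point of $\Omega$ otherwise. We claim that {\it no cell has points strictly on both sides of $c$}. By \eqref{jensen}, this implies that $c$ is null.

By Lemma~\ref{l:extreme}, the ends of $G\cap c$ are not in $\Omega$, so $c\cap\Omega\subset G$. Put $\Omega_\pm=\Omega\cap\{\pm\ell>0\}$. A cell meeting both $\Omega_+$ and $\Omega_-$ would cross $c\cap\Omega$, and its relative interior would meet $G^0$. So every cell, except at most one contained in $c$, meets exactly one of $\Omega_\pm$. Call it positive or negative accordingly. By symmetry, it suffices to show that no negative cell meets $\{\ell>0\}$.

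Suppose that one does. The connected set $\Delta^0\cap\{\ell>0\}$ is covered by the closure of the union of the positive cells and that of the negative cells, and it meets both. So it contains a point $w$ with links $[w,p_+]$ and $[w,p_-]$, formed from positive and negative cells respectively. The link $[w,p_\pm]$ misses the open set $\Omega_\mp$, and $\pm\ell(p_\pm)\ge0$. In particular $w\notin\Omega_+$, so $B(w)\le0$.

\smallskip\noindent
{\it Case 1: $B(w)<0$.} Then $B(p_\pm)>0$, and the points of $(w,p_\pm)$ near $p_\pm$ lie in $\Omega_\pm$. The two links are therefore distinct. They are not opposite, since $\Omega$ is convex and $w\notin\Omega$. So they span a triangle $T$ whose interior meets both $\Omega_+$ and $\Omega_-$. By Lemma~\ref{l:triangle}, $T$ is covered by two cells containing $w$, and these must have opposite signs. One contains $T\cap\Omega_+$ and the other $T\cap\Omega_-$, so both contain the segment $T^0\cap\Omega\cap c$. Both also contain $w\notin c$, so their interiors meet. This is a contradiction.

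\smallskip\noindent
{\it Case 2: $B(w)=0$.} As $[w,p_-]$ misses $\Omega_+$, we have $B=0$ on it. Let $q$ be the point where it meets $c$. By concavity, $q$ is an end of the interval $c\cap\Omega$, so $q\in G$. Each negative cell $G_i$ defining the link contains a segment from $w_i$ to a point of $\Omega_-$ close to $p_i$. These segments cross $c$ at points of $\Delta^0\setminus\Omega$ which tend to $q$. Hence $q$ is not an end of $c$, and $q\in(w,p_-)$.

Since $M_G>0=B(p_-)$, remark $(*)$ shows that $(w,p_-)$ misses $G^0$. So the line of the link supports $G$ at $q$, and $q$ is an extreme point of $G$. The triangle spanned by the link and a point of $c\cap\Omega$ contains a neighbourhood of $q$ in $G$, and $B\ge0$ on this triangle. This contradicts Lemma~\ref{l:extreme}.

\smallskip
The claim is proved, and (b) follows. For (c), let $G$ have dimension $2$, and let $\widehat G$ be the intersection of $\Delta$ with the half-planes which support $G$ at points of $\Omega$. Let $G_x$ be another cell. A segment from $x$ to a point of $G^0\cap\Omega$ meets $\partial G$ within $\Omega$. The cell $G_x$ does not cross the supporting chord there, so $G_x^0$ misses the interior of $\widehat G$. By (a), almost every point of $\widehat G$ lies in $G$, so $G=\widehat G$.

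Finally, let $Q$ be a convex polygon whose interior meets no null chord. By (a) and (b), $Q^0$ meets the interior of a two-dimensional cell, and by (c) it is contained in that cell. \qed

\section{Proof of Propositions~\ref{p:finite} and \ref{p:ode}}\label{AppendixB}
By Lemma~\ref{l:null}, the set $\cN=\cN(E,E')$ is compact and totally ordered, and both ends of a chord move strictly monotonically with it.

\subsection{Proof of Proposition~\ref{p:finite}}
Suppose that $E$ and $E'$ are adjacent, and that $(a,b)$ is the member of $\cN$ closest to their common vertex. It cuts off a triangle $T$ whose interior meets no null chord, so $B$ is affine on $T$. The function $g=1-2(x/a+y/b)$ has zero integral on $T\cap\partial\Delta$, and $\int_TBg\,d\mu=-\frac{ab}6B(\frac a2,\frac b2)$. This is not zero, by Lemma~\ref{l:null}(b), which contradicts $\cL_T(g)=0$. So $\cN$ is empty.

In general, if $\cN$ has more than one element and is not an arc, it has two consecutive members $c_1$ and $c_2$. They bound a quadrilateral $Q$ whose interior meets no null chord. So $B$ agrees on $Q$ with the affine function $A=s_Q$, and $B\le A$ on $\Delta$. We must show that $\cN=\{c_1,c_2\}$.

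First, $E$ and $E'$ are not parallel, by an observation from \cite[\S4]{Sz}. Indeed, we could otherwise write $Q=\{(x_0(y)+tJ(y),y):0\le t,y\le1\}$, with $x_0$ and $J$ affine. There is an affine function $A'$ of $y$ such that $\cL_{Q,A'}$ vanishes on $1$ and $y$. Integrating along the segments $t={\rm const}$, one sees that $\cL_{Q',A'}$ vanishes on all affine functions, for each $Q'=\{0\le t\le t'\}$. Then $A'=A$, and all these segments would be null.

We may thus use the coordinates \eqref{coordinates}, with $c_i=(a_i,b_i)$, $a_1<a_2$ and $b_1<b_2$. The computation below is related to the stability criteria for quadrilaterals in \cite{ACG,lars}, but does not use them. Let $T_{a,b}$ be the triangle with vertices $0$, $(a,0)$ and $(0,b)$. For affine $g$, put
$$\Lambda_{a,b}(g)=\int_0^ag(x,0)\,dx+\int_0^bg(0,y)\,dy-\int_{T_{a,b}}Ag\,d\mu .$$
Set $\ell_{a,b}=ab-bx-ay$ and $\psi(a,b)=(\Lambda_{a,b}-\Lambda_{a_1,b_1})(\ell_{a,b})$. Since $c_1$ is null, every chord $(a,b)$ joining $E$ to $E'$ satisfies
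\begin{equation}\label{comparison}
\cL\big((\ell_{a,b})_+\big)=\psi(a,b)+\int_{S}(A-B)\,|\ell_{a,b}|\,d\mu\ \ge\ \psi(a,b),
\end{equation}
where $S\subset\Delta$ is the symmetric difference of $T_{a,b}$ and $T_{a_1,b_1}$. Equality holds on the rectangle $[a_1,a_2]\times[b_1,b_2]$. So $\psi\ge0$ on this rectangle, and $\psi>0$ in its interior.

As $\ell_{a,b}$ vanishes on the moving chord, $\dot\psi=(\Lambda_{a,b}-\Lambda_{a_1,b_1})(\dot\ell_{a,b})$ along any path. Also $\Lambda_{a_2,b_2}=\Lambda_{a_1,b_1}$, because $A=s_Q$. Hence $\psi$ and $d\psi$ vanish at $c_1$ and $c_2$. Differentiating again, the Hessian of $\psi$ at either point, in the direction $(\dot a,\dot b)=(pa,qb)$, is
$$K(p,q)=(ab)^2\Big(\frac{p^2}b+\frac{q^2}a-\int_0^1B\big((1-r)a,rb\big)\big((1-r)p+rq\big)^2dr\Big).$$
We know that $K\ge0$ when $pq\ge0$. The coefficient of $pq$ is $-\frac13(ab)^2B(\frac a2,\frac b2)<0$. It follows that $K$ is positive semidefinite, and that a non-zero vector in its kernel has $pq>0$.

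Write $A=A_0+A_1x+A_2y$. Direct integration gives
$$\Lambda_{a,b}(\ell_{a,b})=\tfrac12ab(a+b)-\tfrac1{24}a^2b^2(4A_0+A_1a+A_2b).$$
So, in terms of $\tau=ab$,
$$\psi=a\,P(\tau)+b\,R(\tau)-\tau N(\tau),$$
where $P$ and $R$ are polynomials of degree $\le2$ and $N$ has degree $\le1$. The polynomial $D=4PR-\tau N^2$ has degree $\le4$, and satisfies
\begin{equation}\label{identity}
\tau D(\tau)=\psi\,(\psi+2\tau N)-(aP-bR)^2 .
\end{equation}
Along the hyperbola $(ae^r,be^{-r})$, the first two derivatives of $\psi$ are $aP-bR$ and $aP+bR$. Hence at $c_1$ and $c_2$
\begin{equation}\label{positive}
aP=bR=\tfrac12\tau N=\tfrac12K(1,-1)>0 .
\end{equation}
The right hand side of \eqref{identity} thus vanishes to second order at both points. With $\tau_i=a_ib_i$, we conclude that
$$D=\kappa\,(\tau-\tau_1)^2(\tau-\tau_2)^2$$
for some constant $\kappa$.

By \eqref{positive}, near $c_1$ the set $\{aP=bR\}$ is a smooth curve $\Gamma$ parametrized by $\tau$. Restricting \eqref{identity} to $\Gamma$ shows that $\kappa$ is a positive multiple of the value of $K$ on the tangent to $\Gamma$. So $\kappa\ge0$. If $\kappa=0$, this tangent has $pq>0$, so $\Gamma$ enters the interior of the rectangle, and $\psi=0$ on $\Gamma$ near $c_1$. This is impossible, so $\kappa>0$.

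Therefore $4PR>\tau N^2\ge0$ for all positive $\tau\ne\tau_1,\tau_2$. Together with \eqref{positive}, this shows that $P$ and $R$ are positive for all $\tau>0$. For $\tau\ne\tau_1,\tau_2$ we get
$$\psi\ge2\sqrt{\tau PR}-\tau N>0 .$$
A third member of $\cN$ would have $\tau<\tau_1$ or $\tau>\tau_2$, and by \eqref{comparison} it could not be null. \qed

\subsection{Proof of Proposition~\ref{p:ode}}
Suppose first that $E$ and $E'$ are not parallel, and parametrize $\cN$ by $t=\frac12\log(ab)$. The functions $a$ and $b$ are increasing, hence Lipschitz. Almost everywhere, $\dot a=(1+m)a$ and $\dot b=(1-m)b$, with $|m|\le1$. In the coordinates $(x,y)=(\frac{1+\xi}2a,\frac{1-\xi}2b)$ we have $d\mu=\frac12ab\,(1+m\xi)\,d\xi\,dt$. By Lemma~\ref{l:null}(b), $B=k(1+z\xi)$, with $k>0$ and $z$ continuous in $t$.

For the quadrilateral $Q'$ between any two members of $\cN$, the functional $\cL_{Q'}$ vanishes on affine functions. Differentiate this in $t$, and put $U=6/b$ and $V=6/a$. For almost all $t$ and all affine functions $g(\xi)$, we get
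\begin{equation}\label{balance}
(1+m)U\,g(1)+(1-m)V\,g(-1)=3k\int_{-1}^1g(\xi)(1+z\xi)(1+m\xi)\,d\xi .
\end{equation}
For $g=\frac{1\pm\xi}2$, the right hand side is $k\big((1\pm m)(1\pm z)+2\big)$. So $m\ne\pm1$, and
\begin{equation}\label{UV}
U=B^++\frac{2k}{1+m},\qquad V=B^-+\frac{2k}{1-m},
\end{equation}
where $B^\pm=k(1\pm z)$ are the values of $B$ at the ends of the chord. This is \eqref{ab}. It shows that $m$ is continuous on the closed interval, with $|m|<1$. So $a$ and $b$ are $C^1$, with positive derivatives. As $B$ is concave along the edges, the $B^\pm$ are locally Lipschitz in the open interval, and then so is $m$.

Let $A_t\ge B$ be an affine function which touches $B$ at the midpoint of the chord, hence along the whole chord. Put $\alpha=A_t(0)$. For almost all $t$, the derivatives of $B$ and $A_t$ along the edges agree at the ends of the chord. Therefore
\begin{equation}\label{linear}
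\dot B^\pm=(1\pm m)(B^\pm-\alpha),\qquad\dot U=-(1-m)U,\qquad\dot V=-(1+m)V .
\end{equation}
After substituting \eqref{UV}, these are four linear equations for $\dot B^+$, $\dot B^-$, $\dot m$ and $\alpha$. Adding the last two with weights $(1+m)^2$ and $(1-m)^2$ eliminates $\dot m$. Using the first two, we are left with
\begin{equation}\label{alpha}
\alpha=\frac{2k(1+mz)}{1+m^2}.
\end{equation}
Substituting back gives \eqref{ode}. So \eqref{linear} has a unique solution, and is equivalent to \eqref{ode} and \eqref{alpha} together.

A locally Lipschitz solution of \eqref{ode} is analytic. Ours is analytic up to the ends of the interval, since it is continuous there. The chords thus rule a quadrilateral in the sense of Definition~\ref{d:ruling}, on which $B$ is analytic and $dB=dA_t$ along each ruling.

The first two entries on the right of \eqref{ode} are $\frac12\partial_mI$ and $-\frac12\partial_zI$, so $I$ is constant. The first two equations of \eqref{linear} say that $\dot A_t$ vanishes at both ends of the ruling. Differentiating \eqref{alpha}, we find
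\begin{equation}\label{envelope}
\dot A_t=\dot\alpha\Big(1-\frac xa-\frac yb\Big),\qquad\dot\alpha=-\frac{2k(1-m^2)^2}{(1+m^2)^3}\,I .
\end{equation}
Now $\alpha$ is the value at $0$ of the tangent line to the concave function $B(\cdot,0)$ at the point $a>0$, so it is non-decreasing. Hence $I\le0$, and $I=0$ exactly when $A_t$ is independent of $t$.

Suppose finally that $E\subset\{y=0\}$ and $E'\subset\{y=1\}$. Let the chords join $(a,0)$ to $(b,1)$, and take $t=\frac12(a+b)$, so that $\dot a=1+m$ and $\dot b=1-m$. Then \eqref{balance} and \eqref{UV} hold with positive constants $U$ and $V$, and the same regularity follows. Now $\dot B^\pm=(1\pm m)\beta$, where $\beta=\partial_xA_t$. Differentiating \eqref{UV} gives
$$\beta\Big(1\pm m+\frac2{1\pm m}\Big)=\pm\frac{2k\,\dot m}{(1\pm m)^2}.$$
These two equations force $\beta=\dot m=0$. So $k,z,m$ are constant, and $B$ is an affine function of $y$. \qed

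\begin{thebibliography}{99}
\bibitem{Abreu} M. Abreu, {\it K\"ahler geometry of toric varieties and extremal metrics}, Internat. J. Math. 9 (1998), 641--651.
\bibitem{AAS} V. Apostolov, H. Auvray and L. M. Sektnan, {\it Extremal K\"ahler Poincar\'e type metrics on toric varieties}, J. Geom. Anal. 31 (2021); arXiv:1711.08424.
\bibitem{ACG} V. Apostolov, D. M. J. Calderbank and P. Gauduchon, {\it Ambitoric geometry II: Extremal toric surfaces and Einstein 4-orbifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015), 1075--1112.
\bibitem{Caffarelli} L. A. Caffarelli, {\it Interior $W^{2,p}$ estimates for solutions of the Monge--Amp\`ere equation}, Ann. of Math. 131 (1990), 135--150.
\bibitem{CG} L. A. Caffarelli and C. E. Guti\'errez, {\it Properties of the solutions of the linearized Monge--Amp\`ere equation}, Amer. J. Math. 119 (1997), 423--465.
\bibitem{calabi} E. Calabi, {\it Extremal K\"ahler metrics}, in: Seminar on Differential Geometry, Princeton Univ. Press, 1982, 259--290.
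\bibitem{CFM} P. Cartier, J. M. G. Fell and P.-A. Meyer, {\it Comparaison des mesures port\'ees par un ensemble convexe compact}, Bull. Soc. Math. France 92 (1964), 435--445.
\bibitem{CLS} B. Chen, A.-M. Li and L. Sheng, {\it Uniform K-stability for extremal metrics on toric varieties}, J. Differential Equations 257 (2014), 1487--1500.
\bibitem{CC} X. Chen and J. Cheng, {\it On the constant scalar curvature K\"ahler metrics (II): Existence results}, J. Amer. Math. Soc. 34 (2021), 937--1009.
\bibitem{DT} H. De March and N. Touzi, {\it Irreducible convex paving for decomposition of multidimensional martingale transport plans}, Ann. Probab. 47 (2019), 1726--1774.
\bibitem{Do} S. K. Donaldson, {\it Scalar curvature and stability of toric varieties}, J. Differential Geom. 62 (2002), 289--349.
\bibitem{Do5} S. K. Donaldson, {\it Interior estimates for solutions of Abreu's equation}, Collect. Math. 56 (2005), 103--142.
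\bibitem{Figalli} A. Figalli, {\it The Monge--Amp\`ere equation and its applications}, European Math. Soc., 2017.
\bibitem{GKR} D. Gale, V. Klee and R. T. Rockafellar, {\it Convex functions on convex polytopes}, Proc. Amer. Math. Soc. 19 (1968), 867--873.
\bibitem{GKL} N. Ghoussoub, Y.-H. Kim and T. Lim, {\it Structure of optimal martingale transport plans in general dimensions}, Ann. Probab. 47 (2019), 109--164.
\bibitem{Guillemin} V. Guillemin, {\it Kaehler structures on toric varieties}, J. Differential Geom. 40 (1994), 285--309.
\bibitem{LN} N. Q. Le and T. Nguyen, {\it Global $W^{1,p}$ estimates for solutions to the linearized Monge--Amp\`ere equations}, J. Geom. Anal. 27 (2017), 1751--1788.
\bibitem{LLS} A.-M. Li, Z. Lian and L. Sheng, {\it Extremal metrics on toric manifolds and homogeneous toric bundles}, arXiv:2110.08491.
\bibitem{LSY} C. Li, L. Sheng and Y. Yao, {\it K-unstable toric varieties and secondary polytopes}, arXiv:2610.05179.
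\bibitem{lars} L. M. Sektnan, {\it An investigation of stability on certain toric surfaces}, New York J. Math. 24 (2018), 317--354.
\bibitem{Sz} G. Sz\'ekelyhidi, {\it Optimal test-configurations for toric varieties}, J. Differential Geom. 80 (2008), 501--523.
\bibitem{Sz2} G. Sz\'ekelyhidi, {\it The Calabi functional on a ruled surface}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009), 837--856.
\bibitem{TW} N. S. Trudinger and X.-J. Wang, {\it The Bernstein problem for affine maximal hypersurfaces}, Invent. Math. 140 (2000), 399--422.
\bibitem{WZ} X.-J. Wang and B. Zhou, {\it On the existence and nonexistence of extremal metrics on toric K\"ahler surfaces}, Adv. Math. 226 (2011), 4429--4455.
\bibitem{Zhou} B. Zhou, {\it The first boundary value problem for Abreu's equation}, Int. Math. Res. Not. (2012), 1439--1484.
\end{thebibliography}

\end{document}
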